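\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\mathbf H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The sharp range for relativistic vacuum boundary Euler]{The relativistic Euler equations with a physical vacuum boundary: the sharp Sobolev range, and rougher solutions with H\"older vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
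Disconzi, Ifrim and Tataru proved that the relativistic Euler equations with a physical vacuum boundary are locally well-posed in the weighted Sobolev spaces $\bH^{2k}$ for $2k>2k_0+1$, where $2k_0$ is the scaling exponent. We settle the remaining range above scaling, and lower the threshold in every dimension $d$ when the vorticity is H\"older continuous. Specifically:
(i) for $d=1$, well-posedness holds for all $2k>2k_0$;
(ii) for $d\ge2$, it fails for all $2k_0<2k\le 2k_0+1$, including the endpoint;
(iii) for data with H\"older continuous vorticity, it holds for $2k>2k_0+\frac34$ if $d\geq3$, and for $2k>2k_0+\frac78$ if $d=2$.
All results are valid for every equation of state $p=\varrho^{\kappa+1}$, $\kappa>0$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study a gas in Minkowski space $\mathbb M^{d+1}$ with energy density $\varrho$, relativistic velocity $\mathbf u$ and pressure $p=\varrho^{\kappa+1}$, $\kappa>0$. The tensor $(p+\varrho)\mathbf u\otimes\mathbf u+p\,\mathbf m$, where $\mathbf m$ is the metric, is divergence free. The gas fills a bounded domain $\Omega_t=\{\varrho>0\}$, whose boundary $\Gamma_t$ moves with the fluid. The sound speed $c_s=\sqrt{p'(\varrho)}<1$ obeys the \emph{physical vacuum} condition $c_s^2\approx\dist(x,\Gamma_t)$.

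Disconzi, Ifrim and Tataru \cite{DIT} proved local well-posedness in exactly those spaces of their scale in which Sobolev embedding makes the velocity Lipschitz. The purpose of this article is to find out what happens below that threshold.

\subsection{The good variables}
We use the variables of \cite{DIT}. Put $\beta=1/\kappa$, $r=(1+\beta)\varrho^\kappa$ and $f=(1+\varrho^\kappa)^{1+\beta}$. Let $v$ be the spatial part of $f\mathbf u$, and set
\[
v^0=\sqrt{f^2+|v|^2},\qquad \tilde v=v/v^0,\qquad D_t=\partial_t+\tilde v\cdot\nabla .
\]
Then $u=(r,v)$ solves
\begin{equation}\label{eq}
D_tr+rG^{ij}\partial_iv_j+ra_1v\cdot\nabla r=0,\qquad D_tv+a_2\nabla r=0 .
\end{equation}
The coefficients are smooth functions of $u$, and $a_2=\partial v^0/\partial r>0$. The matrix $G$ is a positive multiple of the positive definite matrix $\mathsf H=\partial\tilde v/\partial v$, and $\mathsf H=\beta G+O(r)$.

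We view $v$ as a one-form and the vorticity $\omega=\curl v$ as a two-form. With $n^0=(p+\varrho)\mathbf u^0/f\approx r^\beta$, the system is equivalent to
\begin{equation}\label{cons}
\partial_tn^0+\dv(n^0\tilde v)=0,\qquad \partial_tv+\iota_{\tilde v}\omega+dv^0=0 .
\end{equation}
Hence, if $X$ is the flow of $\tilde v$ and $F=\nabla X$, then
\begin{equation}\label{cauchy}
X(t)^*\omega(t)=\omega(0),\qquad r(t,X)^\beta\det F\approx r(0)^\beta .
\end{equation}

\subsection{Function spaces and the control norm}
A \emph{state} is a pair $u=(r,v)$ on a bounded Lipschitz domain $\Omega$, with $r\approx\dist(x,\partial\Omega)$ and $\sup\kappa r<1$. For $U=(s,w)$ and integers $m\ge0$, set
\[
\|U\|_{\cH}^2=\int_\Omega r^{\beta-1}(s^2+r|w|^2)\,dx,\qquad
\|U\|_{\cH^{2m}}^2=\sum_{a=0}^m\sum_{j\le m+a}\|r^a\nabla^jU\|_{\cH}^2 .
\]
These spaces belong to an interpolation scale $\cH^{2k}$, $k\ge0$; see \cite[Section 2]{IT}. The scaling exponent is
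\[
2k_0=d+1+\beta,\qquad\text{and we write}\qquad \sigma=2k-2k_0 .
\]
For $k>k_0$, the space $\bH^{2k}$ consists of the states which lie in $\cH^{2k}$. As in \cite{DIT}, $u_n\to u$ in $\bH^{2k}$ means the following. The $r_n$ are uniformly nondegenerate and, suitably extended, converge to $r$ in the Lipschitz norm. Moreover, for each $\eps>0$ some $\tilde u$, smooth near $\overline\Omega$, satisfies
\[
\|u-\tilde u\|_{\cH^{2k}(\Omega)}\le\eps,\qquad\limsup_n\|u_n-\tilde u\|_{\cH^{2k}(\Omega_n)}\le\eps .
\]
Our control norm, which dominates the one in \cite{DIT}, is
\[
B=1+\|\nabla v\|_{L^\infty}+\|\nabla r\|_{C^{1/2}} .
\]

\subsection{The main results}
By local well-posedness we mean existence in $C([0,T];\bH^{2k})$, uniqueness in a class containing the smooth solutions, and continuous dependence on the data.

\begin{theorem}[The sharp range]\label{t:sharp}
Let $k>k_0$. The system \eqref{eq} is locally well-posed in $\bH^{2k}$ if and only if $d=1$ or $2k>2k_0+1$.
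\end{theorem}

The case $2k>2k_0+1$ is \cite[Theorem 1.2]{DIT}. The rest follows from the next three theorems. Set
\[
\eps_d=\tfrac18\quad(d=1,2),\qquad \eps_d=\tfrac14\quad(d\ge3).
\]

\begin{theorem}[H\"older vorticity]\label{t:holder}
Let $d\geq1$, $1-\eps_d<\sigma\le1$ and $0<4\alpha<\sigma-1+\eps_d$. For each $u_0\in\bH^{2k}$ with $\curl v_0\in C^\alpha$ there are $T>0$ and a solution $u\in C([0,T];\bH^{2k})$ with
\[
\nabla v\in L^1_tC^\alpha,\qquad\nabla r\in L^1_tC^{1/2},\qquad \omega\in L_t^\infty C^\alpha .
\]
It is unique among solutions in $C([0,T];\bH^{2k})$ with $B\in L^1_t$. On sets of data whose vorticity is bounded in $C^\alpha$, the time $T$ is locally uniform and the solution depends continuously on the data in $\bH^{2k}$.
\end{theorem}

The vorticity hypothesis is void for $d=1$ and holds for irrotational flows. It also holds, for some $\alpha>0$, for all the data allowed in \cite{DIT}. So the class of admissible data is enlarged in every dimension.

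\begin{theorem}[One dimension]\label{t:1d}
Let $d=1$ and $0<\sigma<1$. Then \eqref{eq} is locally well-posed in $\bH^{2k}$, with uniqueness in $C([0,T];\bH^{2k})$.
\end{theorem}

\begin{theorem}[Ill-posedness]\label{t:ill}
Let $d\ge2$ and $0<\sigma\le1$, and let $u_*$ be any smooth state. There are smooth solutions $u_n$ and times $t_n\to0$ such that, in $\bH^{2k}$,
\[
u_n(0)\to u_*,\qquad u_n(t_n)\not\to u_* .
\]
If $d\ge3$, one can take $t_n>0$ and $\|u_n(t_n)\|_{\cH^{2k}}\to\infty$.
\end{theorem}

For $d=2$ the times may be negative. This suffices for Theorem \ref{t:sharp}, because \eqref{eq} is invariant under $(t,v)\mapsto(-t,-v)$. We do not claim that $\eps_d$ is optimal. For $d\geq2$, the best exponent for irrotational flows, or for flows with H\"older vorticity, remains open.

\subsection{Historical comments}
For the Newtonian problem, smooth solutions were constructed by Coutand and Shkoller \cite{CS} and by Jang and Masmoudi \cite{JM}. Ifrim and Tataru \cite{IT} developed the Eulerian theory for $2k>2k_0+1$, and Liu and Luo \cite{LL} treated variable entropy. In the relativistic case, \cite{DIT} was preceded by the a priori estimates of \cite{JLM,HSS}. To our knowledge, the threshold has not previously been lowered or shown to be sharp for either model.

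The closest work is that of Avadanei \cite{Av1,Av2}, who asked whether Strichartz estimates can lower the threshold. For the linearized irrotational Newtonian problem he identified the gallery modes, and showed that they rule out $L^2_tL^\infty$ bounds below $2k_0+\frac12$. He also proved Strichartz estimates on a flat model and on an explicit affine background. Lemma \ref{l:str} below is a variant of his model estimate. The nonlinear problem requires, in addition, estimates on arbitrary rough backgrounds.

Several other ideas are borrowed. Freezing coefficients on frequency dependent time intervals is due to Bahouri and Chemin \cite{BC} and Tataru \cite{T}; for water waves see \cite{ABZ,Ai}. Additional regularity of the vorticity is used, away from vacuum, in \cite{DLMS,W}. Our regularization scales and the use of frequency envelopes come from \cite{IT}. Theorem \ref{t:ill} follows the strategy of Bourgain and Li \cite{BL}, which is to create a large deformation and then insert a short wave. For this we use a logarithmic bound in the spirit of \cite{BKM} and the geometric optics of \cite{FV}. The relativistic hodograph transform is due to Khalatnikov \cite{Kh}.

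\subsection{Outline of the paper}
Section \ref{s:spaces} recalls the estimates of \cite{DIT} and constructs a regularization which commutes with the curl. Section \ref{s:model} concerns the linearized equation in a half space. Section \ref{s:diff} contains the central estimate: on average in time, the gradient of the difference of two solutions is controlled by its curl, up to an error smaller than what Sobolev embedding gives. Theorems \ref{t:holder} and \ref{t:ill} are deduced from it in Sections \ref{s:rough} and \ref{s:ill}. Section \ref{s:1d} proves Theorem \ref{t:1d}.

\section{Function spaces}\label{s:spaces}

\subsection{The known estimates}
By \cite[Section 2.3]{DIT},
\begin{equation}\label{morrey}
\cH^{2j}\subset\mathcal C^\gamma:=C^{1+\gamma}\times C^{\frac12+\gamma},\qquad 0<\gamma<j-k_0 .
\end{equation}
Fix a reference state $u_*\in\bH^{2k}$ and $0<\gamma<\min(\sigma,1)/4$. Extend $u_*$ to $\R^d$ in $\mathcal C^{2\gamma}$, so that $r_*$ is negative outside $\overline{\Omega}_*$ and constant near infinity. A state $u$ is \emph{$\eta$-close} to $u_*$ if $\{r_*>\eta\}\subset\Omega$ and $\|u-u_*\|_{\mathcal C^\gamma(\Omega)}\le\eta$.

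Let $\cU$ be the set of $\eta_0$-close states, with $\eta_0$ small. Implicit constants are uniform on $\cU$. We fix a smooth vector field $\bn$, supported near $\Gamma_*$, such that $\bn\cdot\nabla r\gtrsim1$ near the boundary for all states in $\cU$. On $\cU$ the parameter $A$ of \cite{DIT} is bounded, and it is small on small balls. For two states put
\[
\cD(u_1,u_2)=\int_{\Omega_1\cap\Omega_2}(r_1+r_2)^{\beta-1}\big((r_1-r_2)^2+(r_1+r_2)|v_1-v_2|^2\big)\,dx .
\]

\begin{theorem}[{\cite[Theorems 1.2--1.4 and Section 4]{DIT}}]\label{t:known}
Smooth data in $\cU$ generate smooth solutions, which continue as long as they stay in $\cU$ and $\int B\,dt<\infty$. For smooth solutions in $\cU$ and integers $m$,
\[
\|u(t)\|_{\cH^{2m}}\lesssim e^{C\int_0^tB}\|u(0)\|_{\cH^{2m}} .
\]
For any two solutions in $\cU$ with $B_1,B_2\in L^1_t$,
\[
\cD(u_1,u_2)(t)\lesssim e^{C\int_0^t(B_1+B_2)}\,\cD(u_1,u_2)(0).
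\]
\end{theorem}

\subsection{Regularization}
Fix a large integer $m$ and put $J=[m/2]$. Let $\Omega$ be the domain of a state in $\cU$, or the intersection of two such domains. For a large frequency $\lambda$ choose a smooth function
\[
\rho\approx\lambda^{-2}+\dist(x,\R^d\setminus\Omega),\qquad|\nabla^j\rho|\lesssim\rho^{1-j},\qquad\text{and put}\quad \ell=\lambda^{-1}\rho^{1/2}.
\]
Cover the $c\lambda^{-2}$ neighborhood of $\Omega$ by boundedly overlapping balls $Q$ of radius $c\ell$, where $c$ is small. Define
\[
\|U\|_{\cX_\lambda(E)}^2=\sum_Q\sum_{j\le J}|Q|\,\rho^{\beta-1}\ell^{2j}\Big(\|\nabla^js\|^2_{L^\infty(Q\cap E)}+\rho\|\nabla^jw\|^2_{L^\infty(Q\cap E)}\Big).
\]
By default $E$ is the whole neighborhood. A \emph{nearby domain} is the domain of a state in $\cU$ whose boundary is within $c\lambda^{-2}$ of $\partial\Omega$. The $\cX_\lambda$ norm controls the $\cH$ norm on every nearby domain. If $\|U\|_{\cX_\lambda(E)}\le\fa\lambda^{-2k_0-1}$, then on $E$, for $j\le J$,
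\begin{equation}\label{point}
|\nabla^jw|\lesssim\fa\lambda^{2j-2}(\lambda^2\rho)^{-\frac j2-\frac d4-\frac\beta2},\qquad
|\nabla^js|\lesssim\fa\lambda^{2j-3}(\lambda^2\rho)^{-\frac{j-1}2-\frac d4-\frac\beta2}.
\end{equation}

\begin{lemma}\label{l:reg}
There are linear operators $\Psi_\lambda$ with the following properties. Let $\Omega',\Omega''$ be nearby domains and let $U$ be defined in $\Omega'$. Then $\Psi_\lambda U$ is smooth in the neighborhood of $\Omega$ above, and depends only on the values of $U$ in a set $\Omega^\circ$ where $r\approx\rho$. Moreover,
\begin{gather}
\|\Psi_\lambda U\|_{\cX_\lambda}+\lambda^{-2m}\|\Psi_\lambda U\|_{\cH^{2m}(\Omega'')}\lesssim\|U\|_{\cH(\Omega^\circ)},\qquad
\|\Psi_\lambda U\|_{\cH^{2m}(\Omega'')}\lesssim\|U\|_{\cH^{2m}(\Omega')},\label{reg1}\\
\|U-\Psi_\lambda U\|_{\cX_\lambda(\Omega')}+\|(\Psi_{2\lambda}-\Psi_\lambda)U\|_{\cX_\lambda}\lesssim\lambda^{-2m}\|U\|_{\cH^{2m}(\Omega')}.\label{reg2}
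\end{gather}
The operators are uniformly bounded on $\mathcal C^{2\gamma}$, and $\|\curl\Psi_\lambda w\|_{C^\alpha}\lesssim\|\curl w\|_{C^\alpha}$ for $0<\alpha<1$.
\end{lemma}

\begin{proof}
We use de Rham's smoothing. Take $\varphi\in C_0^\infty(\R^{1+d})$ supported near $(1,0)$, with integral one and vanishing moments of orders $1,\dots,2m+2$. Set
\[
\phi_y(x)=x+\ell(x)\big(y_0\bn(x)+y'\big),\qquad\Psi_\lambda U=\int\phi_y^*U\,\varphi(y)\,dy,
\]
where $s$ is pulled back as a function and $w$ as a one-form. For $x\in Q$, the points $\phi_y(x)$ lie in a ball $Q'$ of radius $\approx\ell$ on which $r\approx\rho$. Changing variables from $y'$ to $\phi_y(x)$ gives
\begin{equation}\label{kernel}
\ell^j\|\nabla^j\Psi_\lambda f\|_{L^\infty(Q)}\lesssim|Q|^{-1/2}\|f\|_{L^2(Q')},\qquad j\ge0 .
\end{equation}
This proves the first bound in \eqref{reg1}.

If $P$ has polynomial coefficients of degree at most $2m$, then $\phi_y^*P$ is a polynomial in $y$, equal to $P$ at $y=0$. Hence $\Psi_\lambda P=P$. By Poincar\'e's inequality we may therefore replace $f$ by $\ell^j\nabla^jf$ on the right of \eqref{kernel}, for $j\le2m$. This proves the second bound. Subtracting Taylor polynomials in \eqref{kernel} also gives boundedness on H\"older spaces, for forms of any degree. Since pullbacks commute with $d$, the bound for the curl follows.

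For \eqref{reg2}, it now suffices to approximate $w$ by a polynomial $P_Q$ on $CQ\cap\Omega'$. If $\rho\gg\lambda^{-2}$, Sobolev's inequality gives
\[
\ell^j|\nabla^j(w-P_Q)|\lesssim\ell^{2m}|Q|^{-1/2}\|\nabla^{2m}w\|_{L^2(CQ)},\qquad\text{and}\quad\ell^{2m}=\lambda^{-2m}\rho^m .
\]
If $\rho\approx\lambda^{-2}$, we use Sobolev's integral formula over cones in the direction $\bn$. On such a cone $r(x')\gtrsim|x-x'|$, so for $m-j>(d+\beta)/2$,
\[
\ell^j|\nabla^j(w-P_Q)|\lesssim\lambda^{-2m}|Q|^{-1/2}\rho^{-\beta/2}\|r^{\beta/2}\nabla^mw\|_{L^2(C'Q\cap\Omega')}.
\]
The same bounds hold for $s$, with $\beta-1$ in place of $\beta$. Summing over $Q$ gives \eqref{reg2}.
\end{proof}

\begin{lemma}\label{l:pair}
The boundaries of $u_1,u_2\in\cU$ are within distance $C\cD(u_1,u_2)^{1/(2k_0)}$ of each other. If their distance is at most $c\lambda^{-2}$, then
\[
\|u_2-u_1\|_{\cX_\lambda(\Omega_1\cap\Omega_2)}\lesssim\|u_2-u_1\|_{\cH(\Omega^\circ)}+\lambda^{-2m}\big(\|u_1\|_{\cH^{2m}}+\|u_2\|_{\cH^{2m}}\big),
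\]
and the first term on the right is $O(\cD^{1/2})$. If $u_1$ is extended to $\Omega_2$ and its norm is taken there, then the bound holds in $\cX_\lambda(\Omega_2)$.
\end{lemma}

\begin{proof}
Suppose that $r_1=0$ and $r_2=\mu$ at a boundary point of $\Omega_1\cap\Omega_2$. Then $|r_1-r_2|\approx r_1+r_2\approx\mu$ on an interior ball of radius $\approx\mu$, so $\cD\gtrsim\mu^{2k_0}$. For the other claims, apply Lemma \ref{l:reg} to
\[
u_2-u_1=\Psi_\lambda(u_2-u_1)+(1-\Psi_\lambda)u_2-(1-\Psi_\lambda)u_1 .\qedhere
\]
\end{proof}

\subsection{Frequency envelopes}
For integers $h$ we write $\Psi^h=\Psi_{2^h}$, and we set
\[
c_h(U)=2^{2hk}\inf_{U=U'+U''}\big(\|U'\|_\cH+2^{-2hm}\|U''\|_{\cH^{2m}}\big).
\]
By interpolation, $\|U\|_{\cH^{2k}}\approx\|c_h(U)\|_{\ell^2}$. Lemma \ref{l:reg} gives
\begin{equation}\label{env}
\|\Psi^hU\|_{\cH^{2m}}\lesssim2^{2h(m-k)}c_h(U),\qquad\|(\Psi^{h+1}-\Psi^h)U\|_{\cX_{2^h}}\lesssim2^{-2hk}c_h(U).
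\end{equation}
Conversely, directly from the definition,
\begin{equation}\label{sum}
2^{2hk}\|V_h\|_\cH+2^{2h(k-m)}\|V_h\|_{\cH^{2m}}\le b_h\quad\Longrightarrow\quad c_h\Big(\sum V_j\Big)\lesssim\sum_j2^{-|h-j|}b_j .
\end{equation}

\begin{lemma}\label{l:top}
States $u_n\in\cU$ converge to $u\in\cU$ in $\bH^{2k}$ if and only if the boundaries converge, $u_n\to u$ locally uniformly in $\Omega$, and the sequences $c_h(u_n)$ are bounded in $\ell^2$ with uniformly small tails.
\end{lemma}

\begin{proof}
Necessity follows from $c_h(u_n)\le c_h(u_n-\tilde u)+C(\tilde u)2^{-2h(m-k)}$. For sufficiency, the convergence of $r_n$ follows from \eqref{morrey} and compactness. Take $\tilde u=\Psi^hu$ and write $u_n-\tilde u=(1-\Psi^h)u_n+\Psi^h(u_n-u)$. By \eqref{env} and \eqref{sum}, the first term is controlled by the tail of $c_j(u_n)$ over $j\geq h$. The second tends to zero for fixed $h$.
\end{proof}

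\section{The model linearized equation}\label{s:model}

Write $y=(y',z)\in\R^d_+$ and $\cH_0=L^2(z^{\beta-1})\times L^2(z^\beta)$. Consider
\begin{equation}\label{model}
\partial_tU=\cA U+\mathcal F,\qquad\cA(s,w)=-(\beta w_d+z\dv w,\ \nabla s).
\end{equation}
We close $\nabla$ starting from $C_0^\infty(\overline{\R^d_+})$, and define the other entry of $\cA$ through the adjoint. Then $\cA$ is skew-adjoint, and its domain contains all compactly supported Lipschitz pairs. Given $\Lambda\ge2$, decompose
\[
U=U_{lo}+U_{hi}+(0,W)
\]
according to the spectral regions $0<|i\cA|\le\Lambda$, $|i\cA|>\Lambda$ and $\cA=0$. Then $\curl W=\curl w$. Also $\dv(z^\beta W)=0$ weakly, with test functions that need not vanish at $z=0$.

\begin{lemma}\label{l:str}
Let $q=2$ if $d=1$, $q=4$ if $d=2$, and $2<q\le4$ if $d\ge3$. If $|I|\le1$ and $t_0\in I$, then solutions of \eqref{model} satisfy
\[
\|(\Lambda\nabla s_{lo},\nabla w_{lo})\|_{L^q(I;L^\infty)}\lesssim\Lambda^{2k_0+1-\frac1q}\log\Lambda\,\big(\|U(t_0)\|_{\cH_0}+\|\mathcal F\|_{L^1(I;\cH_0)}\big).
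\]
\end{lemma}

\begin{proof}
By Duhamel's formula we may assume that $\mathcal F=0$ and $U=U_{lo}$. On the first component, $-\cA^2$ acts as $-z\Delta-\beta\partial_z$.

Let $d\ge2$. At tangential frequency $\xi$, this operator has the complete system of Laguerre eigenfunctions $e^{-|\xi|z}L_n^{(\beta-1)}(2|\xi|z)$, with eigenvalues $(2n+\beta)|\xi|$. Thus $U$ is an orthogonal sum of waves with phases $e^{\pm it\sqrt{(2n+\beta)|\xi|}}$, where $(2n+\beta)|\xi|\le\Lambda^2$.

On functions $e^{-|\xi|z}P(z)$ with $\deg P\le n$, the norm of $\partial_z$ in $L^2(z^\beta dz)$ is $O((n+1)|\xi|)$. Indeed, $(L_j^{(\beta)})'=-\sum_{i<j}L_i^{(\beta)}$ and $\|L_i^{(\beta)}\|^2\approx(i+1)^\beta$, so differentiation of polynomials of degree at most $n$ has Hilbert--Schmidt norm $O(n)$. Consequently $f=(\Lambda\nabla s,\nabla w)$ satisfies
\[
\|\partial_z^if\|_{L^2(z^\beta)}\lesssim\Lambda^{2+2i}\|U\|_{\cH_0},
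\]
and the same holds for each wave. Sobolev's inequality on intervals of length $\Lambda^{-2}$ gives
\begin{equation}\label{sobz}
\sup_z|f|\lesssim\sum_{i\le\beta+2}\Lambda^{\beta+1-2i}\|\partial_z^if\|_{L^2(z^\beta dz)} .
\end{equation}
By Bernstein's inequality in $y'$, the frequencies $|\xi|\le1$ contribute $O(\Lambda^{\beta+3})\|U\|_{\cH_0}$, which is acceptable.

Now fix $n$ and a dyadic range $|\xi|\approx\mu\ge1$. The Hessian of $|\xi|^{1/2}$ is nondegenerate on $\R^{d-1}\setminus0$. The non-endpoint Strichartz estimate \cite{KT} and scaling therefore give
\[
\|e^{\pm it\sqrt{(2n+\beta)|D|}}g\|_{L^qL^\infty}\lesssim\mu^{\frac{d-1}2}((n+1)\mu)^{-\frac1{2q}}\|g\|_{L^2}.
\]
Apply this to $\partial_z^if$ for each fixed $z$, and use \eqref{sobz} and Minkowski's inequality. Summing over $\mu\lesssim\Lambda^2/(n+1)$, we find that the $n$-th mode $U_n$ contributes
\[
O\big(\Lambda^{2k_0+1-\frac1q}(n+1)^{-\frac{d-1}2}\big)\|U_n\|_{\cH_0}.
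\]
The Cauchy--Schwarz inequality over $n\lesssim\Lambda^2$ finishes the proof for $d\geq2$.

For $d=1$ we use the Hankel transform. The generalized eigenfunctions are $\phi(\zeta^2z)$, where $\phi(x)=x^{(1-\beta)/2}J_{\beta-1}(2\sqrt x)$. The eigenvalue is $\zeta^2$, and the spectral measure is a multiple of $\zeta^{2\beta-1}d\zeta$. For $j\geq1$, the function $\phi^{(j)}(x^2)$ and its derivative are $O(\langle x\rangle^{1/2-\beta-j})$, hence square integrable. Let $\mathcal K\subset L^\infty$ be the space $H^1$ in the variable $\Lambda\sqrt z$. Then
\[
\|\partial_z^j\phi(\zeta^2z)\|_{\mathcal K}\lesssim\zeta^{2j}(\Lambda/\zeta)^{1/2},\qquad\zeta\le\Lambda .
\]
Plancherel's theorem in $t$, with $j=1$ for $s$ and $j=2$ for $w$, gives $\|f\|_{L^2_t\mathcal K}\lesssim\Lambda^{\beta+5/2}\|U\|_{\cH_0}$, as required.
\end{proof}

For the stationary part, fix $y\in\R^d_+$ and let $D_R=B(y,R)\cap\R^d_+$. Denote by $\|\cdot\|_R$ the $L^2$ average over $D_R$ for the measure $z^\beta dy$.

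\begin{lemma}\label{l:ell}
Suppose that $\dv(z^\beta W)=0$ as above. Suppose also that, for $R\le R_0$, the oscillation of $\curl W$ on $D_R$ is at most $\varpi(R)$, where $\varpi$ is nondecreasing and $\varpi(2R)\lesssim\varpi(R)$. Then for $R\le R_0/2$,
\[
\inf_{P\text{ affine}}\|W-P\|_R\lesssim R^2\int_R^{R_0}\varpi(R')\frac{dR'}{R'^2}+R\,R_0^{-k_0-\frac12}\|W\|_{L^2(z^\beta)}.
\]
\end{lemma}

\begin{proof}
Call $H$ \emph{harmonic} if $\curl H$ is constant and $\dv(z^\beta H)=0$. Each constant two-form $\omega$ is the curl of the linear harmonic field
\[
H^\omega_i=\tfrac12\sum_{j<d}\omega_{ji}y_j+\omega_{di}z\quad(i<d),\qquad H^\omega_d=0 .
\]
We translate it so that it vanishes at the center of $D_R$. Any harmonic field has the form $H^\omega+\nabla\psi$, with $|\omega|\lesssim R^{-1}\|H\|_R$ and $\dv(z^\beta\nabla\psi)=0$. Such functions $\psi$ are smooth up to $z=0$, with the scale invariant estimates \cite{STV}. (Tangential derivatives are controlled by Caccioppoli's inequality, and normal ones by $\psi_z=-z^{-\beta}\int_0^zt^\beta\Delta'\psi\,dt$.) Hence
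\begin{equation}\label{harm}
\|\nabla^2H\|_{L^\infty(D_{R/2})}\lesssim R^{-2}\|H\|_R .
\end{equation}

Let $\omega$ be a value of $\curl W$ in $D_R$. The Poincar\'e lemma on this convex set gives $W=H^\omega+\nabla\psi+W_1$ with $|W_1|\lesssim R\varpi(R)$. Let $\psi_0$ solve $\dv(z^\beta\nabla\psi_0)=0$, with $\psi_0=\psi$ on the spherical part of $\partial D_R$. Testing against $\psi-\psi_0$ gives $\|\nabla(\psi-\psi_0)\|_R\le\|W_1\|_R$. So $H_R=H^\omega+\nabla\psi_0$ is harmonic, and $\|W-H_R\|_R\lesssim R\varpi(R)$.

Now apply \eqref{harm} to $H_{R_0}$ and to the differences $H_{R'}-H_{2R'}$, for dyadic $R'\geq2R$. Take for $P$ the affine Taylor polynomial of $H_{2R}$, and use $\|W\|_{R_0}\lesssim R_0^{-(d+\beta)/2}\|W\|_{L^2(z^\beta)}$.
\end{proof}

\section{Difference estimates}\label{s:diff}

For a modulus of continuity $\varpi$, set
\[
\varpi^*(R)=\int_0^1\min\Big(1,\frac R{R'}\Big)\varpi(R')\frac{dR'}{R'} .
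\]

\begin{proposition}\label{p:key}
Let $\eps>0$ be small, $J\ge3/\eps$, $\lambda$ large and $1\le\fa\le\lambda^{1/4}$. Let $u_1,u_2$ be smooth solutions in $\cU$ on $[0,T]$, $T\le1$. Assume that $U=(s,w)=u_2-u_1$ satisfies, on the common domain $\Omega_t$,
\[
\|U(t)\|_{\cX_\lambda(\Omega_t)}\le\fa\lambda^{-2k_0-1}.
\]
Let $\varpi$ be the modulus of continuity of $\curl w(t)$. Then there is a function $g(t)$ with
\begin{equation}\label{g}
0\le g\lesssim\fa,\qquad\int_0^Tg\,dt\lesssim\fa\lambda^{-\eps_d+C_0\eps}\Big(1+\int_0^TB_1+B_2\,dt\Big),\qquad C_0=C_0(d,\kappa),
\end{equation}
such that in $\Omega_t$,
\begin{equation}\label{key}
\lambda|\nabla s|+\lambda^{-1}|\nabla^2s|\lesssim g,\qquad|\nabla w(x)-\nabla w(x')|\lesssim\varpi^*(|x-x'|)+g .
\end{equation}
\end{proposition}

Averaging over a ball of radius $R$, we also obtain
\begin{equation}\label{key2}
\|\nabla w\|_{L^\infty}\lesssim\varpi^*(R)+g+R^{-1}\|w\|_{L^\infty},\qquad 0<R\leq c .
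\end{equation}

\begin{proof}
We write $\lessapprox$ for bounds which hold up to a factor $\lambda^{C_0\eps}$, and set
\[
\tau=\lambda^{-1/2},\quad R_0=\lambda^{-3/2},\quad R_1=\lambda^{-2-\eps},\quad\Lambda=\lambda^{1+2\eps},\quad\mu=C\fa\lambda^{-3}.
\]
By \eqref{point}, $\Omega_t$ contains $\{r_1>\mu/2\}$, and \eqref{key} always holds with $g=C\fa$. This settles the case $T\le\tau$. Otherwise, divide $[0,T]$ into intervals $I$ of length $\approx\tau$, and put
\[
\theta=|I|^{-1}\int_IB_1+B_2\,dt\ge1 .
\]
It suffices to find $g$ on $I$ with $\int_Ig\lessapprox\fa\lambda^{-\eps_d}\tau\theta$. If $\theta\ge\lambda^{1/4}$, take $g=C\fa$. So we assume $\tau\theta\le\lambda^{-1/4}$, and choose $t_0\in I$ with $B_1(t_0)\le\theta$.

\medskip\noindent\emph{Step 1. The equation for the difference.}
We have $\tilde v_2-\tilde v_1=\beta Gw+O(|s|+r_1|w|+|w|^2)$, where the coefficients are evaluated at $u_1$. Also $|w|+|\nabla s|\lesssim\fa/\lambda$. Subtracting the equations \eqref{eq} thus gives
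\begin{equation}\label{diffeq}
\begin{aligned}
D_t^1s+\beta G(\nabla r_1,w)+r_1G^{ij}\partial_iw_j&=O\big(B_2(|s|+r_1|w|)+r_1|\nabla s|+\fa\lambda^{-1}|w|\big),\\
D^1_tw+a_2\nabla s&=O\big(B_2(|s|+|w|)\big).
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 2. Freezing the coefficients.}
Let $x_0$ be a boundary point of $u_1(t_0)$, and let $\nu,G_0,a$ be the values of $\nabla r_1,G,a_2$ there. Choose a matrix $A$ such that, for some constant $b\approx1$,
\[
\nu\cdot Ay=bz,\qquad ab\,A^{-1}G_0A^{-T}=\mathrm{Id}.
\]
At time $t_0$ use the coordinates $y'=(A^{-1}(x-x_0))'$ and $bz=r_1(t_0,x)-\mu$, in the region $|y|\le C\tau^2$, $z>0$. Transport them by the flow of $\tilde v_1$. This gives charts $x=\Phi_t(y)$ in which $D^1_t=\partial_t$. We call their images \emph{tiles}. For $t\in I$,
\begin{equation}\label{chart}
\begin{gathered}
\nabla\Phi_t=A+O(\tau\theta),\qquad r_1=(bz+\mu)(1+O(\tau\theta)),\qquad (G,a_2)=(G_0,a)+O(\tau),\\
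\nabla r_1=\nu+O\big(\tau\theta+\tau B_1(t)\big).
\end{gathered}
\end{equation}
The first bound follows from $B_1(t_0)\le\theta$ and $\int_IB_1\lesssim\tau\theta$. The second follows from $D^1_tr_1=O(B_1)r_1$, and the third from $D_t^1v_1=O(1)$ and $v_1\in C^{1/2}$. For the last one, $D_t^1\nabla r_1=O(B_1)$ along the boundary trajectory of $x_0$, and $\nabla r_1(t)$ varies by $O(\tau B_1(t))$ across the tile. In particular, the tile lies in $\Omega_t$ and $\rho\approx z+\lambda^{-2}$ there.

Let $\chi$ be a cutoff in $y$ at scale $\tau^2$, and set
\[
\tilde U=(\tilde s,\tilde w)=\chi\,(s,a^{-1}A^Tw)\circ\Phi_t .
\]
Let $N(t)$ be the $\cX_\lambda$ norm of $U(t)$ on the tile. Since $\rho^{-1}\lesssim\lambda^2$ and $\rho=\lambda^2\ell^2$, we have
\begin{equation}\label{order}
\|(|w|+\rho|\nabla w|,\ |\nabla s|)\|_{\cH_0}\lesssim\lambda N,\qquad\|(|\nabla w|,0)\|_{\cH_0}\lesssim\lambda^3N .
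\end{equation}
Therefore $\tilde U$ solves \eqref{model} with
\[
\|\mathcal F\|_{\cH_0}\lesssim\big(\lambda\tau(\theta+B_1)+B_2+\fa+\tau^{-1}\big)N .
\]
Here the first term comes from \eqref{chart} and from $r_1|\nabla s|$, because $\rho\lesssim\tau^2$. The term $\fa$ accounts for $\mu|\nabla w|$ and $\fa\lambda^{-1}|w|$. The last term comes from $\nabla\chi$. As $\lambda\tau^2=1$, the integral of the bracket over $I$ is $O(\theta)$.

Let $x_0$ range over a maximal $\tau^2$-separated set. The tiles then have bounded overlap, and the regions where $\chi=1$ cover $\{R_1\le r_1\lesssim R_0\}$ with a margin $\approx\tau^2\gg R_0$. Let $g_0(t)$ be the supremum, over all tiles, of $\|(\Lambda\nabla\tilde s_{lo},\nabla\tilde w_{lo})\|_{L^\infty}$. Apply Lemma \ref{l:str}, with $q=2+\eps$ if $d\geq3$, and sum the squares over the tiles by Minkowski's inequality. We obtain $\|g_0\|_{L^q(I)}\lessapprox\fa\theta\lambda^{-1/q}$, and hence
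\begin{equation}\label{low}
\int_Ig_0\,dt\lessapprox\fa\,\tau\theta\,(\lambda\tau)^{-1/q}\lessapprox\fa\lambda^{-\eps_d}\tau\theta .
\end{equation}

\medskip\noindent\emph{Step 3. High frequencies.}
Cover the half space by balls $Q'$ as in Section \ref{s:spaces}, at frequency $\lambda^{1+\eps}$. Their radii are $O(\lambda^{-\eps}\ell)$. On each $Q'$, replace $U$ by its Taylor polynomial of degree $J-1$, and replace $\Phi_t$ by an affine map with linear part $A$. This changes $U\circ\Phi_t$ by $O(\tau\theta+\lambda^{-\eps J})$ times the local size of $U$ in the $\cX_\lambda$ norm. Patch these polynomials with a partition of unity, and insert the factors $\chi$ and $a^{-1}A^T$. The result is a smooth pair $V$ with
\[
\|\tilde U-V\|_{\cH_0}\lesssim\tau\theta N,\qquad\|\cA^jV\|_{\cH_0}\lesssim_j\lambda^{(1+\eps)j}N .
\]
The second bound is the count in \eqref{order}, iterated at frequency $\lambda^{1+\eps}$. Taking $j\geq1/\eps$, we conclude that
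\begin{equation}\label{high}
\|\tilde U_{hi}\|_{\cH_0}\lesssim\tau\theta\,\fa\lambda^{-2k_0-1}.
\end{equation}

\medskip\noindent\emph{Step 4. Affine approximation.}
Put $g_1=g_0+\fa\theta\lambda^{-\eps_d}$ and $\varpi^\flat(R)=R\int_R^1\varpi(R')R'^{-2}dR'$. Let $D$ be a ball of radius $R\in[R_1,R_0]$ on which $r_1\ge R$. We claim that
\begin{equation}\label{excess}
\inf_{P\text{ affine}}\fint_D|w-P|\lesssim R\big(\varpi^\flat(R)+\lambda^{C_0\eps}g_1\big),\qquad
\inf_{c\in\R}\fint_D|s-c|\lessapprox\lambda^{-1}R_1g_1\quad\text{if }R=R_1 .
\end{equation}
If $r_1\gtrsim R_0$ on $D$, then \eqref{point} gives $|\nabla w|+\lambda|\nabla s|\lesssim\fa\lambda^{-\eps_d}$, and we are done.

Otherwise we work in a tile. On the preimage of $D$ the weight $z$ is essentially constant, with $R\lesssim z\lesssim R_0$. The low frequencies contribute $Rg_0$ and $\lambda^{-1}R_1g_0$ respectively. By \eqref{high},
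\[
\fint|\tilde w_{hi}|\lessapprox R\,\fa\tau\theta,\qquad\fint|\tilde s_{hi}|\lessapprox\lambda^{-1}R_1\,\fa\tau\theta\lambda^{1/4}.
\]
The factor $\lambda^{1/4}$ bounds $(\lambda^2R_0)^{(1-\beta)/2}$. Both contributions are acceptable.

Where $\chi=1$, we have $\curl\tilde w=a^{-1}A^T(\curl w\circ\Phi_t)A+O(\tau\theta\fa)$. So Lemma \ref{l:ell} applies to the stationary part of $\tilde w$, with modulus $C(\varpi+\tau\theta\fa)$ and outer radius $CR_0$. Its last term is $O(R\fa\lambda^{-3/4})$. Finally, the approximating affine function may be taken with gradient $O(\fa)$. By \eqref{chart} it differs by $O(R\tau\theta\fa)$ from an affine function of $x$. This proves \eqref{excess}.

\medskip\noindent\emph{Step 5. Pointwise bounds.}
Each $x\in\Omega_t$ is within $CR_1$ of a ball $D$ as above with radius $R_1$. At this scale, \eqref{point} shows that $s$ and $w$ are polynomials of degree $J-1$, up to errors which are negligible because $\eps J\geq3$. The equivalence of norms on polynomials and \eqref{excess} give the bounds for $s$. They also give
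\[
|\nabla w(x)-\nabla P_D|+R_1|\nabla^2w(x)|\lesssim\varpi^\flat(R_1)+\lambda^{C_0\eps}g_1,
\]
where $P_D$ is the approximation in \eqref{excess}. Since $R\varpi^\flat(R_1)/R_1\le\varpi^*(R)$ for $R\leq R_1$, this proves \eqref{key} when $|x-x'|\le R_1$.

For larger $R=|x-x'|\le R_0$, connect $x$ to $x'$ by a chain of overlapping balls, with $O(1)$ balls of each dyadic radius in $[R_1,R]$. Summing \eqref{excess} along the chain, as in Campanato's theorem, gives the bound
\[
\int_0^R\varpi^\flat(R')\frac{dR'}{R'}+\lambda^{C_0\eps}g_1\log\lambda=\varpi^*(R)+\lambda^{C_0\eps}g_1\log\lambda .
\]
For $R>R_0$, stop at radius $R_0$, where $|\nabla P_D|\lesssim R_0^{-1}\|w\|_{L^\infty}\lesssim\fa\lambda^{-1/2}$. After increasing $C_0$, the proposition follows from \eqref{low} with $g=\min(C\fa,\lambda^{C_0\eps}g_1)$.
\end{proof}

\section{Rough solutions and continuous dependence}\label{s:rough}

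Here we prove Theorem \ref{t:holder}. Fix $\eps$ so small that
\begin{equation}\label{gap}
4\alpha+(C_0+2)\eps<\sigma-1+\eps_d ,
\end{equation}
and then fix $m$ so that $J\geq3/\eps$. Let $u_0$ range over data which are $\eta$-close to the reference state, with $\eta\ll\eta_0$, and which have bounded $\cH^{2k}$ norm and bounded $C^\alpha$ vorticity. Write $c_h=c_h(u_0)$.

\subsection{Regularization of the data}
For $h\ge h_0$, with $h_0$ large, let $u^h$ be the smooth solution whose data is $\Psi^hu_0$, restricted to the set where its first component is positive. By Lemma \ref{l:reg}, these data are $C\eta$-close and have uniformly $C^\alpha$ vorticity. We strengthen the control norm to
\[
\hat B=B+\|\nabla v\|_{C^\alpha}.
\]
Fix $H$, and assume that on $[0,T]$ the solutions $u^h$, $h_0\le h\le H$, stay in $\cU$ and satisfy $\int_0^T\hat B^h\,dt\le1$. We will improve both assumptions for small $T$, independently of $H$.

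By \eqref{cauchy}, \eqref{env} and Theorem \ref{t:known},
\begin{equation}\label{family}
\|\omega^h\|_{C^\alpha}\lesssim1,\qquad\|u^h\|_{\cH^{2m}}\lesssim2^{2h(m-k)}c_h,\qquad\cD(u^h,u^{h+1})^{1/2}\lesssim2^{-2hk}c_h .
\end{equation}
Lemma \ref{l:pair} and \eqref{point} show that the boundaries of $u^h$ and $u^{h'}$, $h'>h$, are within $C2^{-(2+\sigma)h}$ of each other. On the domain of $u^H(t)$ we may therefore write
\begin{equation}\label{tele}
u^H=\Psi^{h_0}u^{h_0}+\sum_{h<H}V_h+(1-\Psi^H)u^H,\qquad V_h=\Psi^{h+1}(u^{h+1}-u^h)+(\Psi^{h+1}-\Psi^h)u^h .
\end{equation}
By Lemma \ref{l:reg} and \eqref{family}, the terms $V_h$ satisfy the hypothesis of \eqref{sum} with $b_h\lesssim c_h$, and so does the last term with $h=H$. Hence
\begin{equation}\label{prop}
c_h(u^H(t))\lesssim2^{-h}+\sum_j2^{-|h-j|}c_j .
\end{equation}
The same argument applies to each $u^h$, so these are uniformly bounded in $\cH^{2k}$. From now on, constants may depend on $h_0$.

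\subsection{Uniform bounds}
Put $\eps'=\eps/(8m)$. Given $h\le H$, choose integers $h_1<\dots<h_n=h$ with
\[
h_0\le h_1\le2h_0,\qquad(1+\eps')h_j\le h_{j+1}\le(1+2\eps')h_j .
\]
We use these sparse scales, rather than all dyadic ones, to avoid a logarithmic loss in the H\"older norm. Let $\lambda_j=2^{h_j}$ and $U_j=(s_j,w_j)=u^{h_{j+1}}-u^{h_j}$.

Apply Lemma \ref{l:pair} at frequency $\lambda_j$, estimating the interior $\cH$ norm by summing dyadic differences. It shows that Proposition \ref{p:key} applies to $U_j$ with $\fa=\lambda_j^{1-\sigma+\eps}\le\lambda_j^{1/4}$. By \eqref{g} and \eqref{gap}, the resulting functions $g_j$ satisfy
\begin{equation}\label{gsum}
\sum_j\int_0^T\lambda_j^{4\alpha}g_j\,dt\lesssim\sum_j\min\big(\lambda_jT,\lambda_j^{-\eps}\big),
\end{equation}
which tends to zero with $T$, uniformly in the choice of scales.

By \eqref{family}, $\varpi^*(R)\lesssim R^\alpha$. So \eqref{key}, and \eqref{key2} with $R=\lambda_j^{-3/2}$, give
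\[
\|\nabla s_j\|_{C^{1/2}}\lesssim g_j,\qquad\|\nabla w_j\|_{L^\infty}\lesssim\lambda_j^{-3\alpha/2}+g_j .
\]
For $|x-x'|=R$ we obtain
\[
\frac{|\nabla w_j(x)-\nabla w_j(x')|}{R^\alpha}\lesssim
\begin{cases}
\lambda_j^{-\alpha/2}+\lambda_j^\alpha g_j,&R\ge\lambda_j^{-1},\\
1+\lambda_j^{4\alpha}g_j,&\lambda_j^{-4}<R<\lambda_j^{-1},\\
\lambda_j^{-1},&R\le\lambda_j^{-4},
\end{cases}
\]
where the last case uses \eqref{point}. For each $R$, the middle case occurs for only $O(1/\eps')$ indices $j$.

To sum on a common domain, let $\Sigma_j(x)=x+C\lambda_j^{-11/4}\bn(x)$ for $j<n$, and $\Sigma_n=\mathrm{id}$. Then $\Sigma_j$ maps the domain of $u^h$ into that of $U_j$, and
\[
\nabla u^h=\nabla u^{h_1}\circ\Sigma_1+\sum_{j<n}\nabla U_j\circ\Sigma_j+\sum_{j<n}\big(\nabla u^{h_{j+1}}\circ\Sigma_{j+1}-\nabla u^{h_{j+1}}\circ\Sigma_j\big).
\]
Interpolating between $\cH^{2k}$ and $\cH^{2m}$ and using \eqref{morrey}, we get
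\[
|\nabla^2r^{h_{j+1}}|\lesssim\lambda_j^{5/4},\qquad|\nabla^2v^{h_{j+1}}|\lesssim\lambda_j^{9/4}.
\]
Hence the terms of the last sum are $O(\lambda_j^{-1/8})$ in $C^{1/2}\times C^\alpha$. The first term is bounded, by \eqref{family}. Altogether,
\[
\hat B^h\lesssim1+\sum_j\lambda_j^{4\alpha}g_j .
\]
By \eqref{gsum}, $\int_0^T\hat B^h\,dt\to0$ as $T\to0$, uniformly in $h$ and $H$. In particular $u^h(t)$ and its boundary stay uniformly close to their initial values. Interpolation with the $\mathcal C^{2\gamma}$ bound from \eqref{prop} shows that $u^h(t)$ is $\eta_0/2$-close for small $T$. This closes the bootstrap. By Theorem \ref{t:known}, all the $u^h$ exist on a common interval $[0,T]$.

\subsection{The limit}
By \eqref{family} and the uniform $\cH^{2k}$ bound, the boundaries converge as $h\to\infty$, and $u^h$ converges in $C^1_{loc}$ in the interior. The limit $u$ is a solution. It inherits the bounds for $\omega$ and, by Fatou's lemma, those for $\int\hat B\,dt$. Passing to the limit in \eqref{tele} shows that $u(t)$ satisfies \eqref{prop}. Uniqueness follows from the difference bound in Theorem \ref{t:known}, applied on successive short intervals.

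Finally, let $u_{0,n}\to u_0$ in $\bH^{2k}$ with bounded $C^\alpha$ vorticities, and let $t_n\to t$. The difference bound and the uniform H\"older bounds show that $u_n(t_n)\to u(t)$ locally uniformly, and that the boundaries converge. By Lemma \ref{l:top} and \eqref{prop}, the envelopes of $u_n(t_n)$ have uniformly small tails. Lemma \ref{l:top} then gives $u_n(t_n)\to u(t)$ in $\bH^{2k}$. This proves both continuity in time and continuous dependence. \qed

\section{Ill-posedness}\label{s:ill}

In this section $d\ge2$, the reference state $u_*$ is smooth, and $x_0\in\Gamma_*$ is fixed. We measure the deformation of a solution by
\[
\Xi(t)=\|F(t)^{-1}\|_{L^\infty}.
\]
Put $\zeta=r(t,X)/r(0)$. Since $X^{-1}$ maps a shortest path to $\Gamma_t$ onto a path to $\Gamma_0$, we have $\zeta\gtrsim\Xi^{-1}$. Thus \eqref{cauchy} gives
\begin{equation}\label{deform}
\det F\approx\zeta^{-\beta}\lesssim\Xi^\beta,\qquad|F|\lesssim\Xi^{\beta+d-1},\qquad|\omega(t)|\lesssim\Xi^2\|\omega(0)\|_{L^\infty}.
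\end{equation}

\subsection{Large deformations}
We first show that a small vortex can be added at the boundary, with control of the solution for as long as the deformation stays bounded.

\begin{lemma}\label{l:add}
Let $u_1$ be a smooth solution on $[0,T]$, $T\le1$, which is $\eta$-close for some $\eta<\eta_0$. Assume that $\Xi_1<K$ and $|\omega_1(0)|\le M$. Let $V\in C_0^\infty(\R^d;\R^d)$, and let $u_2$ be the solution with data
\[
u_1(0)+\big(0,\delta V((x-x_0)/\delta)\big).
\]
If $\delta$ is small enough, then $u_2$ exists up to the time $T'$ which is the smaller of $T$ and the first time when $\Xi_2=K$. Moreover,
\[
\int_0^{T'}B_2\,dt\le C(K,M,V)\Big(1+\int_0^TB_1\,dt\Big),
\]
and $u_2-u_1\to0$ in $\mathcal C^\gamma$ as $\delta\to0$, uniformly in time. Here $u_1$ is smoothly extended.
\end{lemma}

\begin{proof}
Put $\lambda=\delta^{-1/2}$ and $\Theta(t)=\int_0^tB_1+B_2$. By a continuity argument, we may assume that $u_2$ stays in $\cU$ and that $\Theta$ is at most a large constant independent of $\delta$. For small $\delta$, Theorem \ref{t:known} and Lemma \ref{l:pair} show that $U=u_2-u_1$ satisfies
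\[
\|U(t)\|_{\cX_\lambda(\Omega^2_t)}\le\fa(t)\lambda^{-2k_0-1},\qquad\fa(t)=Ce^{C\Theta(t)} .
\]
By \eqref{point}, this gives the convergence in $\mathcal C^\gamma$. Proposition \ref{p:key}, with $\fa=\sup\fa(t)$, provides a function $g$ with $\int g\,dt\to0$.

By \eqref{deform} and \eqref{point}, $\varpi(R)\lesssim_{K,M,V}\min(1,\fa(t)\lambda^2R)$. So \eqref{key2} with $R=\fa(t)\lambda^{-2}$ yields
\[
\|\nabla w\|_{L^\infty}\lesssim_{K,M,V}1+\log\fa(t)+g
\]
on the common domain. The rest of $\Omega^2_t$ is a layer of width $O(\lambda^{-3})$. By \eqref{point}, including it changes this bound, and the first bound in \eqref{key}, by $o(1)$. Hence
\[
B_2\lesssim_{K,M,V}B_1+\Theta+g .
\]
Gronwall's inequality improves the bootstrap assumption and proves the lemma.
\end{proof}

\begin{proposition}\label{p:def}
For all large $K$ and all $\eta>0$ there is a smooth $\eta_0/2$-close solution on an interval $[0,T']$, $T'\le\eta$, with
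\[
r(0)=r_*,\qquad\|u(0)-u_*\|_{\cH^{2k_0+1}}\le\eta,\qquad\Xi(T')=K .
\]
\end{proposition}

\begin{proof}
Choose $T\le\eta$ so that the solution $\bar u$ with data $u_*$ is $\eta_0/4$-close on $[0,T]$, with $\Xi\le2$. Let $\nu_0=\nabla r_*(x_0)$, let $T_0=\ker\nu_0$, and let $e$ be a unit covector orthogonal to $\nu_0$. Take $V\in C_0^\infty$ with $\curl V(0)=e\wedge\nu_0$. Consider the data
\[
v^j(0)=v_*+\frac MN\sum_{i\le j}\delta_iV\Big(\frac{x-x_0}{\delta_i}\Big),\qquad j\le N,
\]
where the $\delta_i$ are distinct powers of $1/4$. By \eqref{sum}, the perturbation has norm $O(M/\sqrt N)$ in $\cH^{2k_0+1}$. Its curl is $O(M)$. We choose $M=M(K,T)$ below, and then $N\gg(M/\eta)^2$.

Apply Lemma \ref{l:add} successively, choosing each $\delta_j$ after the preceding ones. If $\Xi$ reaches $K$ at some step, we are done. Otherwise we obtain a solution $u=u^N$ on $[0,T]$ with $\Xi<K$ and $\int_0^TB\,dt\le\Theta$, where $\Theta$ does not depend on the $\delta_j$.

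Let $\nu(t)$ be the value of $\nabla r$ along the trajectory of $x_0$, and let $\bar\nu(t)$ be the same quantity for $\bar u$. By taking the $\delta_j$ small we can arrange that $u$ is $\eta_0/2$-close and that
\begin{equation}\label{normal}
|\nu-\bar\nu|\le\Theta^{-1}.
\end{equation}
We show that this is impossible for large $M$. The reason is that a large vorticity at a boundary whose normal hardly moves must produce shear.

All quantities below are evaluated along the trajectory of $x_0$, and constants depend on $K$ but not on $M$. Let $\langle\cdot,\cdot\rangle$ be the inner product given by $\mathsf H^{-1}$; its time derivative is bounded. Since $\partial_j\tilde v=\mathsf H\partial_jv+O(1)$, the first identity in \eqref{cauchy} reads
\begin{equation}\label{inv}
\langle\dot Fa,Fb\rangle-\langle Fa,\dot Fb\rangle=M(e\wedge\nu_0)(a,b)+O(|a||b|).
\end{equation}
Define $n(t)$ by $\nu_0(n)=1$ and $\langle Fa,Fn\rangle=0$ for all $a\in T_0$. Since $FT_0=\ker\nu$, we have $Fn=\mathfrak m\mathsf H\nu$ for a bounded scalar $\mathfrak m$. Therefore, for $a\in T_0$,
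\[
\langle\dot Fa,Fn\rangle=\mathfrak m\,\nu(\dot Fa)=-\mathfrak m\,\dot\nu(Fa).
\]
Differentiate $\langle Fa,Fn\rangle=0$, and add \eqref{inv} with $b=n$. This gives
\[
\langle Fa,F\dot n\rangle=Me(a)+2\mathfrak m\,\dot\nu(Fa)+O(|a|),\qquad a\in T_0 .
\]
Now choose $a=a(t)\in T_0$ so that $\langle Fa,Fb\rangle=e(b)$ for all $b\in T_0$. Then $e(a)\gtrsim1$. Since $\dot n\in T_0$, we obtain
\[
\frac d{dt}e(n)\ge cM+2\dot\nu(\mathfrak mFa)-C .
\]
The vector $\mathfrak mFa$ is bounded, and its derivative is $O(B)$ because $|\dot F|+|\dot\nu|\lesssim B$. Write $\dot\nu=\dot{\bar\nu}+(\nu-\bar\nu)^{\textstyle\cdot}$ and integrate the second part by parts. By \eqref{normal}, $\int_0^T\dot\nu(\mathfrak mFa)\,dt=O(1)$. As $n$ is bounded, we conclude that $MT\le C(K)$. This is false for large $M$.
\end{proof}

\subsection{Amplification of short waves}

\begin{lemma}\label{l:wkb}
Let $u$ be a smooth $\eta_0/2$-close solution on $[0,T]$, and let $k>k_0$. Let $y\in\Omega_0$ and $|\xi_0|=1$. Evaluate $\zeta$ and $\xi=F^{-T}\xi_0$ at $(T,y)$. For every $\eta>0$ there is a smooth solution $u'$ on $[0,T]$ such that $u'(0)-u(0)$ is compactly supported in $\Omega_0$ and
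\[
\|u'(0)-u(0)\|_{\cH^{2k}}\lesssim\eta,\qquad\|u'(T)\|_{\cH^{2k}}\gtrsim\eta\,\zeta^k|\xi|^{2k}\big(\zeta^\beta/|\xi|\big)^{\frac1{d-1}} .
\]
The implicit constants depend only on $\cU$ and $k$.
\end{lemma}

\begin{proof}
\emph{An approximate solution.}
Let $\mathcal L$ denote the Lie derivative. The linearization of the second equation in \eqref{cons} is
\[
(\partial_t+\mathcal L_{\tilde v})w+\iota_{\mathsf Hw+s\,\partial_r\tilde v}\,\omega+d(a_2s)=0 .
\]
Let $D_t\phi=0$ and $\phi(0)=\xi_0\cdot x$. For large $\Lambda$ set
\[
Z=\Lambda^{-2k}\operatorname{Re}\big[(\Lambda^{-1}\pi,\ b+\Lambda^{-1}b_1)e^{i\Lambda\phi}\big].
\]
Choose $b$ real, with
\begin{equation}\label{amp}
\mathsf H(d\phi,b)=0,\qquad(\partial_t+\mathcal L_{\tilde v})b+\iota_{\mathsf Hb}\,\omega=0\mod d\phi .
\end{equation}
This is a linear ODE along trajectories. We take $b(0)$ supported in a neighborhood of $y$ so small that $r$, $d\phi$, $F$ and the solution operator of the ODE are essentially constant across the resulting tube.

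Choose $\pi$ to cancel the multiple of $d\phi$ left over in \eqref{amp}. The leading term in the linearized equation for $s$ vanishes because $G(d\phi,b)=0$. Choose $b_1$ so that $irG(d\phi,b_1)$ cancels the next term. Since $2k\ge2$, the quadratic terms are smaller still. Hence $u+Z$ solves \eqref{eq} with an error of size $O(\Lambda^{j-2k-1})$ in $C^j$, supported in the tube.

The map $b\mapsto\iota_{\mathsf Hb}\omega$, compressed to the $\mathsf H$-orthogonal complement of $d\phi$, is antisymmetric and so has trace zero. Therefore the $d$-form $d\phi\wedge b^1\wedge\dots\wedge b^{d-1}$ is transported, for any $d-1$ solutions $b^i$ of \eqref{amp}. It follows that the map $b(0)\mapsto b(T)$ has determinant $\approx(|\xi|\det F)^{-1}\approx\zeta^\beta/|\xi|$. We may thus choose the direction of $b(0)$ so that
\begin{equation}\label{growth}
|b(T)|\gtrsim(\zeta^\beta/|\xi|)^{\frac1{d-1}}|b(0)| .
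\end{equation}
Normalize $b$ by $r(0,y)^k\|b(0)\|_{L^2(r^\beta)}=\eta$. Interpolation between $\cH$ and $\cH^{2m}$ gives $\|Z(0)\|_{\cH^{2k}}\lesssim\eta$ for large $\Lambda$.

\medskip\noindent\emph{The exact solution.}
Let $u'$ have data $(u+Z)(0)$. In this paragraph and the next, constants may depend on $u$ and $b$, but not on $\Lambda$. Assume, as a bootstrap, that $u'$ stays in $\cU$ and that $\int B'\,dt$ is at most a large constant. Then $\|u'\|_{\cH^{2m}}\lesssim\Lambda^{2m-2k}$. We claim that
\begin{equation}\label{close}
\cD(u',u+Z)^{1/2}\lesssim\Lambda^{-2k-1}.
\end{equation}
Divide $[0,T]$ into finitely many steps, independent of $\Lambda$, so short that light rays from the tube do not reach the boundary within one step. On each step, let $\hat u$ be the exact solution which starts from $u+Z$. It equals $u$ near the boundary. In the interior, \eqref{eq} is symmetrized by $\operatorname{diag}(1,rG/a_2)$. Since $2k>d+1$, the standard energy method shows that $\hat u$ exists on the step, with $\|\hat u-u-Z\|_{H^j}\lesssim\Lambda^{j-2k-1}$ and bounded $B$. Applying Theorem \ref{t:known} to $u'$ and $\hat u$ on each step proves \eqref{close}.

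Now use Lemma \ref{l:pair} with $\lambda=\Lambda^{1+1/(2m)}$, extending $u$ smoothly. Since $k>k_0$, for large $m$ we get
\[
\|u'-u-Z\|_{\cX_\lambda(\Omega'_t)}\lesssim\Lambda^{-2k-1}=o(\lambda^{-2k_0-1}).
\]
By \eqref{point}, $u'-u\to0$ in $C^{3/2}\times C^1$. This closes the bootstrap.

\medskip\noindent\emph{The lower bound.}
At time $T$, put $\psi=b\cos(\Lambda\phi)$, and consider the functional $U\mapsto\int r^\beta w\cdot\psi\,dx$. Its norm on $\cH$ is at most $\|\psi\|_{L^2(r^\beta)}$. For large $\Lambda$, integration by parts bounds its norm on $\cH^{2m}$ by $C(\Lambda|\xi|r^{1/2})^{-2m}\|\psi\|_{L^2(r^\beta)}$. By interpolation, the same bound holds with $k$ in place of $m$.

By \eqref{close}, its value at $u'(T)$ is $\Lambda^{-2k}(\|\psi\|^2_{L^2(r^\beta)}+o(1))$. Hence
\[
\|u'(T)\|_{\cH^{2k}}\gtrsim r^k|\xi|^{2k}\|b(T)\|_{L^2(r^\beta)} .
\]
The measure $r^\beta dx$ is preserved by the flow up to bounded factors, so \eqref{growth} completes the proof.
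\end{proof}

\subsection{Proof of Theorem \ref{t:ill}}
Take $\eta_n\to0$ and $K_n=\eta_n^{-2}$. Let $u_n$ be the solutions on $[0,T_n]$ given by Proposition \ref{p:def}. Choose $y$ and $\xi_0$ so that $K_n/2\le|\xi|\le K_n$, and recall that $\zeta\gtrsim K_n^{-1}$. The amplification factor in Lemma \ref{l:wkb} is at least
\[
cK_n^{2k-1}\quad\text{if }\zeta\ge1,\qquad\qquad cK_n^{k-\frac{1+\beta}2}\ge cK_n^{d/2}\quad\text{if }\zeta\le1\text{ and }d\ge3 .
\]
In both cases $u_n'(0)\to u_*$ in $\bH^{2k}$, while $\|u'_n(T_n)\|_{\cH^{2k}}\to\infty$.

It remains to consider $d=2$ with $\zeta\le1$ along a subsequence. If $u_n(T_n)\not\to u_*$, there is nothing to prove. Otherwise, apply Lemma \ref{l:wkb} backward in time, starting at $T_n$. This replaces $\zeta$ by $\zeta^{-1}\ge1$ and $F^{-1}$ by $F$. In two dimensions $|F|=\det F\,|F^{-1}|\gtrsim K_n$, so the amplification is again at least $cK_n^{2k-1}$. After a translation in time, we obtain the theorem with $t_n=-T_n$. \qed

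\section{The one dimensional problem}\label{s:1d}

Here we prove Theorem \ref{t:1d}. Since $2k>2$, the classical theory of hyperbolic systems applies in the interior. By finite speed of propagation, it suffices to work near one endpoint, with the gas lying to its right. We will use that composition and inversion are continuous operations on $H^s$ functions and diffeomorphisms of $\R^n$, for $s>n/2+1$; see \cite{IKT}.

\subsection{A dyadic description of the norm}
For $U=(s,w)$ on the half line $z\geq0$ and dyadic $\delta$, put
\[
U^\delta(z)=\big(\delta^{-1}s(\delta z),\delta^{-1/2}w(\delta z)\big),\qquad jU=\big(s(0)+s'(0)z,w(0)\big),
\]
and $[U]_\delta=\|(U-jU)^\delta\|_{H^{2k}(1/2,2)}$.

\begin{lemma}\label{l:dyadic}
If $0<\sigma<1$ and $U$ is supported in $[0,1]$, then
\[
\|U\|_{\cH^{2k}}^2\approx|jU|^2+\sum_{\delta\le1}\delta^{-\sigma}[U]_\delta^2 .
\]
\end{lemma}

\begin{proof}
The squared norms $\sum_\delta\delta^{2+\beta-2i}\|U^\delta\|_{H^{2i}(1/2,2)}^2$ form an interpolation scale. They are equivalent to the $\cH$ norm for $i=0$, and they dominate the $\cH^{2m}$ norm for $i=m$. Taking $i=k$, and applying this to $U-jU$ with a cutoff, gives $\lesssim$.

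Conversely, use \eqref{env} to write $U=\sum V_\lambda$ over dyadic $\lambda$, with $\|V_\lambda\|_{\cX_\lambda}\le\lambda^{-2k}c_\lambda$ and $\sum c_\lambda^2\lesssim\|U\|_{\cH^{2k}}^2$. By \eqref{point}, $|jV_\lambda|\lesssim\lambda^{-\sigma}c_\lambda$. Together with Taylor's formula, \eqref{point} also gives
\[
\delta^{-\frac\sigma2}[V_\lambda]_\delta\lesssim(\lambda^2\delta)^{\frac{1-\sigma}2}c_\lambda\quad(\lambda^2\delta\le1),\qquad
\delta^{-\frac\sigma2}|(jV_\lambda)^\delta|\lesssim(\lambda^2\delta)^{-\frac\sigma2}c_\lambda\quad(\lambda^2\delta>1).
\]
These terms are summed by Young's inequality. For $\lambda^2\delta>1$ and $i\le J$, we have $\|V_\lambda^\delta\|_{H^i}\lesssim(\lambda\sqrt\delta)^i\delta^{-1-\beta/2}\|V_\lambda\|_{\cX_\lambda(\delta/2,2\delta)}$. Hence
\[
\delta^{-\sigma}\Big\|\sum_{\lambda^2\delta>1}V_\lambda^\delta\Big\|_{H^{2k}}^2\lesssim\sum_{\lambda^2\delta>1}\lambda^{4k}\|V_\lambda\|^2_{\cX_\lambda(\delta/2,2\delta)} ,
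\]
and summation over $\delta$ completes the proof.
\end{proof}

In particular $[U]_\delta\lesssim\delta^{\sigma/2}$. Also, convergence in $\cH^{2k}$ amounts to convergence of $jU$ and of each $U^\delta$, together with uniformly small tails in the sum. Errors of size $O(\sqrt\delta)$ in $[U]_\delta$ are harmless, because $\sigma<1$.

\subsection{The hodograph transform}
Let $z=\log f=r+O(r^2)$ and $v=f\sinh\vartheta$. Then $c_s^2=\kappa z+O(z^2)$ is a smooth function of $z$. In the frame
\[
e_0=\cosh\vartheta\,\partial_t+\sinh\vartheta\,\partial_x,\qquad e_1=\sinh\vartheta\,\partial_t+\cosh\vartheta\,\partial_x,
\]
the equations \eqref{cons} read $e_0\vartheta+e_1z=0$ and $e_0z+c_s^2e_1\vartheta=0$. The Jacobian of $(t,x)\mapsto(\vartheta,z)$ is $c_s^2(e_1\vartheta)^2-(e_1z)^2$. It does not vanish near the boundary, since $\sqrt z\,\partial_xv=O(z^{\sigma/2})$ and $\partial_xr\approx1$. Set
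\[
S=e^z(x\cosh\vartheta-t\sinh\vartheta),\qquad W=e^z(t\cosh\vartheta-x\sinh\vartheta).
\]
Inverting the Jacobian matrix turns the equations into a linear system for $Z=(S,W)$:
\begin{equation}\label{hod}
W_\vartheta+S_z=0,\qquad S_\vartheta+c_s^2W_z+(1-c_s^2)W=0 .
\end{equation}
The computation is reversible wherever $(\vartheta,z)\mapsto(t,x)$ is a local diffeomorphism. Translations in $(t,x)$ change $Z$ by explicit smooth solutions.

Let $\mathsf w\approx z^\beta$ solve $\mathsf w'/\mathsf w=c_s^{-2}-1$. Then \eqref{hod} generates a unitary group for the energy $\int\mathsf w(c_s^{-2}S^2+W^2)\,dz$, with finite speed of propagation. Smooth data give solutions which are smooth up to $z=0$. Indeed, all $\vartheta$ derivatives have finite energy, and regularity in $z$ follows by integrating $S_z=-W_\vartheta$ and $(\mathsf wW)_z=-\mathsf wc_s^{-2}S_\vartheta$ repeatedly.

The derivative $\partial_z^jZ$ solves the same system with weight $\mathsf wc_s^{2j}$, up to a source $\sum_{i<j}O(1)\partial_z^iW$ in the second equation. Summing the corresponding energies over $j\le2m$ bounds the flow in $\cH^{2m}$. By interpolation and density, \eqref{hod} is well-posed in $\cH^{2k}$, locally in $z$.

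On $z=0$ we have $W_\vartheta=-S_z$ and $S_\vartheta=-W$. Therefore
\begin{equation}\label{bdry}
\frac d{d\vartheta}(t,x)=-a^{-1}(\cosh\vartheta,\sinh\vartheta),\qquad a^{-1}=S_z-S .
\end{equation}

\subsection{Changing the initial curve}
Place a boundary event at $(t,x)=(0,0)$, and let $\vartheta_0$ and $a>0$ be the corresponding values, both in fixed compact sets. We compare two kinds of Cauchy data, regarded as functions of $z$:
\[
\text{\emph{flat data}: }\ Z(\vartheta_0,z)-(z/a,0),\qquad
\text{\emph{curved data}: }\ \Big(x-\frac z{a\cosh\vartheta_0},\ \vartheta-\vartheta_0\Big)\ \text{ on }t=0 .
\]

\begin{lemma}\label{l:transfer}
Let $\delta$ and $\eps$ be small. Suppose that one kind of data, after the rescaling $U\mapsto U^\delta$, has size at most $\eps$ in $H^{2k}(1/4,4)$. Then it determines the other kind on $(1/2,2)$, with size $O(\eps+\sqrt\delta)$ in $H^{2k}$. The correspondence is continuous in $H^{2k}$, jointly with $(a,\vartheta_0)$. Along the curve, $(\vartheta,z)\mapsto(t,x)$ is a local $C^1$ diffeomorphism.
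\end{lemma}

\begin{proof}
Rescale $z$ and $S$ by $\delta$, and $\vartheta-\vartheta_0$ and $W$ by $\sqrt\delta$. The system becomes uniformly hyperbolic, with coefficients depending smoothly on $\delta\ge0$. The solution with vanishing flat data is $a^{-1}(z+\vartheta^2/2,-\vartheta)+O(\delta)$, with all derivatives. Let $V=(V_S,V_W)$ be the difference between $Z$ and this solution.

\emph{Traces.} Use the characteristic coordinates $\xi_\pm=\int c_s^{-1}dz\mp\vartheta$ on the characteristic square over $[1/4,4]$. Suitable smooth multiples $V_\pm$ of $V_S\pm c_sV_W$ satisfy $\partial_{\xi_\mp}V_\pm=b_\pm V_\mp$, with $b_\pm$ smooth. Solving this Volterra system gives
\[
V_\pm=E_\pm(\xi_\pm)+\mathcal R_\pm E,
\]
where $E=(E_+,E_-)$ are the Goursat data. The operator $\mathcal R$ maps $H^{2k}$ into $H^{2k+1}$ of the square. Indeed, after substituting the equation once, $\mathcal R_\pm E$ consists of an integral of $E_\mp$ in its own variable and of an integral of $V_\pm$ in both variables. Each of these gains a derivative.

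Let $\varphi(z)$ be small in $H^{2k}$ and compactly supported in $(1/4,4)$. Restriction to the curve $\vartheta=\varphi(z)$ maps $H^{2k+1/2}$ to $H^{2k}$, and is strongly continuous in $\varphi$. To see this, extend $\varphi$ to an $H^{2k+1/2}$ function in the plane and flatten the curve. Since $H^{2k+1}\subset H^{2k+1/2}$ compactly, the trace of $V$ has the form
\[
V_\pm|_\varphi=(E+\mathcal K_\varphi E)_\pm\circ(\xi_\pm|_\varphi),
\]
where $\mathcal K_\varphi$ is compact on $H^{2k}$ and norm continuous in $\varphi$ and $\delta$. The operator $1+\mathcal K_0$ is injective, by uniqueness for the Cauchy problem, and hence invertible. So for small $\varphi$, the map from flat data to $V|_\varphi$ is an isomorphism of $H^{2k}$. It and its inverse are uniformly bounded and strongly continuous in $\varphi$.

\emph{The curve.} In the original variables, $t=0$ means $W=-S\tanh\vartheta$, and then $x=e^{-z}S/\cosh\vartheta$. After rescaling, these relations become
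\begin{equation}\label{curve}
\varphi=aV_W|_\varphi+\sqrt\delta\,f_1,\qquad x\cosh\vartheta_0=\frac{z+\varphi^2/2}a+V_S|_\varphi+\sqrt\delta\,f_2,
\end{equation}
where $f_1,f_2$ are smooth functions of $(z,\varphi,V_S|_\varphi)$. We cut off $\varphi$ outside $[1/3,3]$. By finite speed of propagation, this has no effect on $(1/2,2)$.

Given curved data, \eqref{curve} determines $V|_\varphi$, with size $O(\eps+\sqrt\delta)$. The isomorphism above then gives the flat data, continuously.

Given flat data, $V$ is $O(\eps)$ in $C^1$. The right side of the first equation in \eqref{curve}, multiplied by the cutoff, maps the $H^{2k}$ ball of radius $C(\eps+\sqrt\delta)$ into itself and is a contraction in $C^0$. So it has a unique fixed point $\varphi$. The second equation then gives $x$, and the $C^1$ smallness of $V$ gives the nondegeneracy of the Jacobian.

For continuity, let the flat data and the parameters converge. Then $\varphi_n\to\varphi$ in $C^0$, with bounded $H^{2k}$ norms. Up to an error which is arbitrarily small in $H^{2k}$ on all these curves, we may replace $V_n$ and $V$ by a smooth solution $V'$, which is still $O(\eps)$ in $C^1$. The product estimate gives
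\[
\big\|V'|_{\varphi_n}-V'|_\varphi\big\|_{H^{2k}}\le C\eps\|\varphi_n-\varphi\|_{H^{2k}}+C(V')\|\varphi_n-\varphi\|_{L^\infty}.
\]
The term $\sqrt\delta f_1$ is treated in the same way. Absorbing the small terms, we find that $\varphi_n\to\varphi$ in $H^{2k}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:1d}}
Passing between $(r,v)$ as functions of $x$ and $(x,\vartheta)$ as functions of $z$ involves an inversion and a composition in each dyadic layer. This is continuous, and preserves the sizes $[\,\cdot\,]_\delta$ up to constants, neighboring layers and errors $O(\sqrt\delta)$.

Thus the initial state gives curved data, with $a\cosh\vartheta_0$ equal to the value of $\partial_xr$ at the endpoint. By Lemmas \ref{l:dyadic} and \ref{l:transfer}, these give flat data in $\cH^{2k}$ for small $z$. The pieces from different layers agree by uniqueness. Cut off these data and solve \eqref{hod}. This yields $Z$, continuous in $\vartheta$ with values in $\cH^{2k}$.

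By \eqref{bdry}, for short times there is a unique boundary event at each time $t$. It moves with the fluid velocity, and its parameters $(a,\vartheta_0)$ depend continuously on $t$. Translate this event to the origin and apply the two lemmas in the opposite direction. We obtain a state in $\cH^{2k}$ at time $t$, on an interval $0<z<z_1$ which is independent of $t$. These states form a $C^1$ solution in the interior, which we patch with the classical interior solution.

Each step is continuous in each layer and preserves the uniform smallness of the tails in Lemma \ref{l:dyadic}. Hence the solution is continuous in $\bH^{2k}$, jointly in the time and the data, and its lifespan is locally uniform.

For uniqueness, take any solution in $C([0,T];\bH^{2k})$. Near the boundary, the derivative of $\vartheta$ with respect to $t$ at fixed $z$ is $-a/\cosh\vartheta+o(1)<0$. So the hodograph map is injective there. It produces a bounded $C^1$ solution of \eqref{hod} in the region between the initial and final curves, both of which are spacelike for \eqref{hod}. Its difference from the solution constructed above has zero Cauchy data. The energy flux of this difference through $z=\eps$ is $O(\eps^\beta)$, so the energy identity shows that it vanishes near $z=0$, for a short time. Interior uniqueness and a continuation argument finish the proof. \qed

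\end{document}
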